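# The Nash–Kuiper Theorem beyond the Onsager Exponent in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $n\ge2$, the Nash–Kuiper theorem for isometric immersions of $n$-dimensional domains into $\mathbb R^{n+1}$ holds in $C^{1,\alpha}$ for some $\alpha>1/3$. The same is true for the von Kármán system, which is the weak form of the Monge–Ampère system. The best exponent previously available was $1/(2n-1)$. Thus the Onsager exponent $1/3$ is not the flexibility threshold in any dimension. The proof combines a planar corrugation with curved crests and an induction on the dimension, in which part of the deficit serves as an additional codimension.

## 1 Introduction

Isometric immersions are flexible when they are rough and rigid when they are smooth. The regularity at which this behaviour changes is unknown. On a bounded domain $\Omega\subset\mathbb R^n$ with smooth boundary, we consider the equation
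$$\nabla u^T\nabla u=g,\qquad u:\Omega\to\mathbb R^{n+1},\tag{NK}$$
and its small-slope limit
$$\tfrac12\nabla v\otimes\nabla v+\operatorname{Sym}\nabla w=\mathcal A,\qquad v:\Omega\to\mathbb R,\quad w:\Omega\to\mathbb R^n.\tag{‡}$$

Nash [N] and Kuiper [Ku] showed that every short immersion is a uniform limit of $C^1$ solutions of (NK). Borisov proved that closed surfaces of positive curvature are rigid in $C^{1,\alpha}$ for $\alpha>2/3$; see [CDS]. Flexibility in $C^{1,\alpha}$ has been established below the following exponents.

| Exponent | Dimension | References |
|---|---|---|
| $1/(n^2+n+1)$ | any | [CDS] for (NK); [LP], [L] for (‡) |
| $1/5$ | $2$ | [DIS] for (NK); [CS1] for (‡) |
| $1/(1+2\Xi_n)$ | any | [SZ] for (‡) |
| $1/3$ | $2$ | [CHI1] for (‡); [CHI2] for (NK) |
| $1/(n^2-n+1)$ | any | [CHI2] |
| $1/(2n-1)$ | any | [I] |

Here $\Xi_n\sim n^2/2$ is the number of rank-one terms in the decomposition lemma of Su and Zhang [SZ]. Two values have been proposed for the threshold. The analogy with Onsager's conjecture suggests $1/3$; see [CHI2], [I], [SZ]. Gromov [G] and De Lellis–Székelyhidi [DS2] suggest $1/2$; see also [DI]. We rule out the first value.

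To state the main lemma, call a pair $(D,h)$ of symmetric 2-tensor fields a *state*. The tensor $D$ is the deficit, and $h$ stands for $\nabla^2v$ or for the second fundamental form. A *correction* consists of a function $\phi$ and a 1-form $w$, and it acts by
$$D\mapsto D-d\phi\otimes d\phi+2\phi h+2\operatorname{Sym}\nabla w,\qquad h\mapsto h+\nabla^2\phi.\tag{1.1}$$

**Main Lemma 1.1.** *For every $n\ge1$ there are exponents $T/2<S<T$ with the following property. For small $s$, a state with $D-\mathrm{Id}=O(s)$ and $h=O(s)$, together with all derivatives, has a correction with new deficit $s^S(\mathrm{Id}+O(s))$ and with $\nabla^2\phi=O(s^{1+S-T})$. More precisely, there is a rule of type $(T,S)$ in the sense of Definition 2.1.*

**Theorem 1.2.** *For every $n\ge2$ there is $\alpha_n>1/3$ such that the following holds for all $\alpha<\alpha_n$.*

1. *If $g\in C^1(\overline\Omega)$ is a Riemannian metric, then every short immersion in $C^1(\overline\Omega,\mathbb R^{n+1})$ is a uniform limit of $C^{1,\alpha}$ solutions of (NK). A short embedding is a uniform limit of such solutions that are embeddings.*
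2. *If $\mathcal A,v^\flat,w^\flat\in C^1(\overline\Omega)$ and $\mathcal A-\frac12\nabla v^\flat\otimes\nabla v^\flat-\operatorname{Sym}\nabla w^\flat>0$ on $\overline\Omega$, then $(v^\flat,w^\flat)$ is a uniform limit of $C^{1,\alpha}$ solutions of (‡).*

Through the reductions recalled in [SZ], part 2 gives the same exponent for very weak solutions of the planar Monge–Ampère equation and of the 2-Hessian equation.

**Remark 1.3.** We do not determine the threshold, and we do not reach $1/2$. The gain $\alpha_n-1/3$ is not computed, and we claim no lower bound for it that is uniform in $n$. Closed manifolds are not treated.

### 1.1 Convex integration: a review

Suppose that one stage multiplies the deficit by $\sigma=s^S$ and the Hessian by $\sigma/\tau$, where $\tau=s^T$. The next corrugation then has amplitude $\tau$, and iteration gives the exponent $S/(2T-S)$. This exceeds $1/3$ exactly when $\sigma^2\ll\tau$.

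A corrugation in one direction lets the deficit in that direction decrease like $\tau$, while the other directions wait. Taking $n$ directions in turn gives $\sigma=\tau^{1/n}$, which is Inauen's exponent. To pass $1/3$, every direction must make progress more than half of the time.

### 1.2 Main ideas of the main lemma

*A gain in the plane.* A corrugation with curved crests creates an error along its crests that depends on its profile. We choose a profile that bends sharply only where the remaining deficit is small. This improves the product of deficit and Hessian by an arbitrarily large constant (Section 3).

*The deficit as a codimension.* As in [CS1] and [SZ], we use symmetric gradients to remove rank-one terms, but we let the directions oscillate. Modulo a symmetric gradient, a rank-one term $\theta\otimes\theta$ can absorb the deficit in other directions, as an extra normal direction would. The model is a herringbone pattern. While we corrugate in one of two distinguished directions, the other one carries a whole stage of dimension $n-2$ (Section 4).

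*Breaking a tie.* These two processes exchange errors, and the exchange nearly conserves a quantity $\Gamma$. This holds the remaining $n-2$ directions at $\sigma=\tau^{1/2}$. A special step decreases $\Gamma$, and the resulting surplus pays for the time spent on the planar gain (Sections 4.5 and 5).

Several tools are borrowed. Lemma 2.2 combines the integration by parts of [CHI2] and [I], Källén's iteration [K], and a partition of unity in the values of a field, as in [DS1]. The last step of Lemma 3.2 is a period-doubling cascade, as in [KM]. Proposition 5.1 plays the role of the induction on skeleta in [CS2]. The use of an arbitrary tensor $h$ to treat (NK) and (‡) together is due to Inauen and Lewicka [IL].

## 2 Preliminaries

### 2.1 Corrections

For 1-forms we write $\theta^2=\theta\otimes\theta$, and $\odot$ for the symmetrized product. Two successive corrections form the single correction $(\phi_1+\phi_2,\ w_1+w_2+\phi_2\,d\phi_1)$. Since $D$ enters (1.1) additively, any part of it may be set aside for later use. Formula (1.1) is invariant under linear changes of variables, and under division of $(D,h,\phi,w)$ by $(A^2,A,A,A^2)$.

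The second idea above is the identity
$$\theta^2+2\operatorname{Sym}\nabla(\psi\theta)=(\theta+d\psi)^2-d\psi^2+2\psi\operatorname{Sym}\nabla\theta.\tag{2.1}$$
It imitates (1.1), with $\operatorname{Sym}\nabla\theta$ in place of $h$, and it leaves the true $h$ unchanged.

If $\vartheta(E)=1$, every symmetric tensor is uniquely of the form $P+\vartheta\odot Q$ with $P(E,\cdot)=0$. We call $\vartheta\odot Q$ its *row* along $E$.

### 2.2 Gauges and rules

Throughout, $s\to0$. All fields may depend smoothly on an auxiliary variable $z\in\mathbb R^p$, with $p$ arbitrary. Corrections act in $x$ only.

A *gauge* $G=(e^1,\dots,e^n;\zeta)$ consists of a coframe on $\mathbb R^n$, depending on $(x,z)$, and a constant $\zeta$. It defines the norm $\sum(e^i)^2+\zeta^2|dz|^2$. We write $U=O_G(a)$ if
$$|\nabla^kU|_G\le C_ka\qquad\text{for all }k\ge0,$$
where $\nabla$ is the Euclidean derivative in $(x,z)$. The constants in a conclusion depend only on the constants in the hypotheses and on the fixed exponents.

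All our gauges satisfy $e^i=O_G(1)$ and are *triangular*. This means that, for some ordering of the coordinates, $e^i=\lambda_i\theta^i$ with constants $\lambda_i$ and
$$\theta^i=(1+o(1))\,dx_i+\sum_{j>i}(\cdots)\,dx_j .$$
The off-diagonal coefficients may be large. We call $\lambda_i$ and $\zeta$ the *frequencies* of $G$.

For a 2-tensor, $U=O_G(a)$ says that the $(i,j)$ entry in the frame dual to $(\theta^i)$ has size $a\lambda_i\lambda_j$, and that each derivative costs the corresponding frequency. Entrywise bounds below always include derivatives in this sense. A field is *slow* if each $x$-derivative gains a further factor $s^c$, for some fixed $c>0$.

**Definition 2.1.** A family of states is *admissible* if $D-\mathrm{Id}$ and $h$ are $O(s)$ in the gauge $(dx;1)$. A *rule* assigns to a state and to $s$ a correction whose value at $x$ depends only on $x$ and on the state in a ball of fixed radius about $x$.

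Put $\sigma=s^S$, $\tau=s^T$ and $G'=(\sigma^{1/2}\tau^{-1}dx;\tau^{-1/2})$. The rule has *type* $(T,S)$, where $0<S<T$, if for every admissible family and all small $s$:

- **(R1)** the new deficit is $\sigma\,\mathrm{Id}+O_{G'}(s\tau^2)$;
- **(R2)** $\nabla^2_{x,z}\phi=O_{G'}(s\tau)$;
- **(R3)** $\phi,w=O_{G'}(s^{-C})$, for a fixed $C$.

The control of the dependence on $z$ is what makes the induction possible. Admissibility is preserved by cutting off $(D-\mathrm{Id},h)$, so rules can be used locally.

After rescaling, the new state is again admissible. Hence a rule of type $(T,S)$ yields rules of type $(kT,kS)$ for all $k\in\mathbb N$. One may also increase $T$. A rule in dimension $n+1$ gives one in dimension $n$: extend the data trivially and restrict the result to a hyperplane.

Every construction below is a finite sequence of local formulas in the data. We will not mention this each time.

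### 2.3 Elimination of a row

**Lemma 2.2.** *There is $\epsilon_1=\epsilon_1(n)>0$ with the following property. Let $G$ be a gauge with slow coframe, $e$ one of its forms, and $E$ the corresponding vector of the dual frame. Let $R=O_G(A^2)$ and $h=O_G(KA)$ be slow, where $1\le K\le s^{-C}$. Assume*
$$|R(E,\cdot)-A^2e|_G\le\epsilon_1A^2.$$
*Then for each $k$ there is a correction $\phi=O_G(A)$, $w=O_G(KA^2)$ that turns $R$ into $P+O_G(s^kA^2)$, where*
$$P(E,\cdot)=0,\qquad P=O_G(KA^2).$$
*For $A=K=1$ and small $s$, the suprema of $|P|_G$ and $|\nabla_x^2\phi|_G$ are at most $C(n)(1+\sup|R|_G+\sup|h|_G)$.*

*Proof.* Assume $A=1$. Let $\omega$ range over the lattice of constant covectors generated by the $\epsilon_0\lambda_i\,dx_i$. At each point, the components of these covectors in the coframe form a triangular lattice with diagonal entries $\epsilon_0(1+o(1))$. Such a lattice has a box as fundamental domain.

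Let $\chi$ be a smooth radial bump supported in $|\omega-e|_G<1/4$, and put $\mathsf M=\sum\chi(\omega)^2\omega\otimes\omega$. Fix $\epsilon_0$ small. By comparison with an integral, $\epsilon_0^n\mathsf M$ is close to a fixed positive diagonal matrix. So for a covector $\beta$ near $e$, the vector $Y=\mathsf M^{-1}\beta$ is close to a positive multiple of $E$. The coefficients
$$c_\omega=\chi(\omega)\sqrt{\omega(Y)/\omega(E)}$$
are then smooth, and $\sum c_\omega^2\,\omega(E)\,\omega=\beta$.

Number the residue classes of the lattice modulo a large fixed integer by $j=j(\omega)\ge0$. By triangularity, two covectors that are active at the same point lie in different classes. Set
$$\phi=\sqrt2\sum_\omega3^{-j}c_\omega\cos(3^j\omega\cdot x).$$
The non-oscillating part of $d\phi^2(E,\cdot)$ is $\beta+\mathcal N(\beta)$, where $\mathcal N(\beta)=\sum9^{-j}(Ec_\omega)\,dc_\omega$. On slow fields, $\mathcal N$ and its Lipschitz bounds are $O(s^{2c})$. Finitely many iterations of $\beta\mapsto R(E,\cdot)-\mathcal N(\beta)$ therefore give $\beta+\mathcal N(\beta)=R(E,\cdot)+O_G(s^k)$.

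All other terms of $-d\phi^2+2\phi h$ have the form $Ue^{i\omega'\cdot x}$, with $U$ slow, $|\omega'|_G\le C$ and $|\omega'(E)|\ge1/2$. The equation
$$2i(V\odot\omega')(E,\cdot)=-U(E,\cdot)$$
has a unique solution $V$, which is slow. Adding $2\operatorname{Sym}\nabla(Ve^{i\omega'\cdot x})$ replaces the row by one of the same form that is smaller by $s^c$. Repeat this finitely many times and take real parts. The last assertion follows by inspecting the leading terms. ∎

**Corollary 2.3.** *In dimension one there is a rule of type $(5,3)$.*

*Proof.* Apply Lemma 2.2 to $R=D-s^3dx^2$, with $A=s$ and $G=(s^{-1}dx;1)$. Here $P=0$. ∎

## 3 A gain in the plane

In this section $C$ is an absolute constant, $C_L$ may depend on $L$, and $\langle\cdot\rangle$ is the mean over a period.

### 3.1 The profiles

**Lemma 3.1.** *For large $L$, and for $(a,\nu)$ in a fixed neighbourhood of $(1,0)$, there are functions $p_\pm,\mathcal G_\pm$ of one variable, smooth in $(a,\nu)$ and with a common period depending only on $L$, such that*
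$$\langle p_\pm\rangle=0,\qquad \mathcal G_\pm'=p_\pm^2+2\nu p_\pm-a,\qquad 0<\pm\mathcal G_\pm\le C,\qquad |\mathcal G_\pm\,p_\pm'|\le C/L.$$
*Each $p_\pm$ changes sign exactly twice per period, and $\langle p_\pm^2\rangle=a$.*

*Proof.* Put $f(\varphi)=\exp(-\frac L2(1+\sin2\varphi))$. Choose a smooth $\chi$ with $\chi(\varphi+\pi)=-\chi(\varphi)$ that equals $1$ on $[\frac\pi4+\frac1L,\frac{5\pi}4-\frac1L]$ and is monotone across the gaps. Then $\chi'$ is supported where $f\le2\min f$.

For small $k$, define the variable $u$ by $du=L(1+k\chi)f\,d\varphi$. Its period does not depend on $k$. Set
$$p_+=\sqrt{2(a+\nu^2)}\,\sin\varphi-\nu,\qquad \mathcal G_+=(a+\nu^2)\Big[(1+k\chi)f-k\int_0^\varphi\chi'f\Big].$$
The function $\mathcal G_+$ is periodic and comparable to $f$. Moreover
$$\frac{d\mathcal G_+}{du}=-(a+\nu^2)\cos2\varphi=p_+^2+2\nu p_+-a,\qquad \Big|\frac{dp_+}{du}\Big|\le \frac C{Lf}.$$
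The $u$-mean of $\sqrt2\sin\varphi$ is $km_L$, where $m_L=\oint\sqrt2\chi f\sin\varphi\big/\oint f$. As $L\to\infty$, $f$ concentrates at $3\pi/4$ and $7\pi/4$, so $m_L\to1$. The choice $k=\nu/(m_L\sqrt{a+\nu^2})$ gives $\langle p_+\rangle=0$. Periodicity of $\mathcal G_+$ then gives $\langle p_+^2\rangle=a$.

Finally put $p_-(u)=p_+(-u)$ and $\mathcal G_-(u)=-\mathcal G_+(-u)$. ∎

### 3.2 Constant data

**Lemma 3.2.** *Fix $L$ large, and let $\varepsilon$ be small depending on $L$. For $(a,c)$ near $(1,0)$, the state $D=dx_1^2+a\,dx_2^2$, $h=c\,dx_1^2$ has a correction whose result satisfies*
$$|D|\le C\varepsilon^9/L,\qquad |h|\le C\varepsilon^{-9}.$$
*The correction is smooth in $(x,a,c)$ and of size at most $\varepsilon^{-C}$. Up to constants depending on $L$ and on the order, each $x$-derivative of the correction or the result costs at most $\varepsilon^{-19/2}$, and each derivative in $(a,c)$ at most $\varepsilon^{-C}$.*

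*Proof.* Write $t=x_2$. A small constant $\eta=\eta(L)$ is chosen in Step 2.

**1. Bending the first direction.** Define $b$ near $1$ by $b^2+c^2b^4+\varepsilon(1+\eta)=a$. Put
$$y=x_1-\sqrt2\,b\cos t,\qquad \kappa=\sqrt2\,b\cos t,\qquad\phi=-\tfrac12cb^2\cos2t,\qquad a_1=1+2c\phi.$$
Thus $dy=dx_1+y_t\,dt$ and $\nabla^2y=\kappa\,dt^2$. We have $\langle a_1y_t\rangle=0$ and $\langle\phi_t^2+a_1y_t^2\rangle=b^2+c^2b^4$. So a periodic $w(t)$ can be chosen such that the new state is
$$D=a_1\,dy^2+\varepsilon(\kappa^2/b^2+\eta)\,dt^2,\qquad h=c\,dy^2-2cy_t\,dy\odot dt+c\kappa^2dt^2.$$

**2. Curved crests.** Use Lemma 3.1 with the parameters $(a_1-\varepsilon^{1/2},c\kappa)$. Take $(p,\mathcal G)=(p_\pm,\mathcal G_\pm)$ where $\pm\kappa\ge\eta_1$.

For $|\kappa|\le\eta_1$, interpolate linearly from $p_-$ to a sine with four sign changes, and from there to $p_+$. Normalize the mean square to $a_1-\varepsilon^{1/2}$; this is possible because no interpolant vanishes identically. Let $\mathcal G$ be a periodic solution of the equation in Lemma 3.1, with its additive constant interpolated.

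Then $|\mathcal G|,|p'|\le C_L$, independently of $\eta_1$. Choose $\eta_1=1/(LC_L^2)$ and $\eta=2C_L\eta_1$. The function $\mathcal E=\eta+\kappa\mathcal G$ satisfies
$$\eta/2\le\mathcal E\le C,\qquad\mathcal E\,|p'|\le C/L.\tag{3.1}$$

Let $\Phi$ be a periodic primitive of $p$, and define $V$ by $2V=\mathcal G-\kappa/b^2-2c\kappa\Phi$. Then $2V'=p^2-a_1+\varepsilon^{1/2}$. The correction
$$\phi=\varepsilon\Phi(y/\varepsilon,t),\qquad w=\varepsilon V(y/\varepsilon,t)\,dy$$
gives
$$D=(\varepsilon^{1/2}+O(\varepsilon))\,dy^2+O(\varepsilon)\,dy\odot dt+(\varepsilon\mathcal E+O(\varepsilon^2))\,dt^2,\qquad h=\varepsilon^{-1}p'\,dy^2+O(1).$$

Apply Lemma 2.2 to $D-\varepsilon\mathcal E\,dt^2$, with $s=\varepsilon$, the coframe $(\varepsilon^{-9/8}dy,\ \varepsilon^{-3/4}dt)$, $A=\varepsilon^{11/8}$ and $K=\varepsilon^{-1/8}$. Up to an arbitrarily high power of $\varepsilon$, we obtain
$$D=\varepsilon\tilde{\mathcal E}\,dt^2,\qquad \tilde{\mathcal E}=\mathcal E+O(\varepsilon^{1/8}),\qquad h=\varepsilon^{-1}p'\,dy^2+O(\varepsilon^{-7/8}).$$
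All frequencies so far are at most $\varepsilon^{-9/8}$.

**3. A cascade.** Choose $\chi\in C_c^\infty(0,\infty)$ with $\sum_{k\in\mathbb Z}\chi(4^kr)^2=1$. Put $B=\varepsilon^{10}$ and
$$\phi=B\sum_k2^{-k}\sqrt{2\tilde{\mathcal E}}\;\chi(4^k\tilde{\mathcal E})\sin(2^k\varepsilon^{1/2}t/B).$$
With $\tilde{\mathcal E}$ frozen, $\phi$ is periodic in $t$ and $\langle\phi_t^2\rangle=\varepsilon\tilde{\mathcal E}$. Take $w=w_2\,dt$, where $w_2$ is periodic and $2\partial_tw_2=\phi_t^2-\varepsilon\tilde{\mathcal E}$ with $\tilde{\mathcal E}$ frozen.

Derivatives falling on $\tilde{\mathcal E}$ contribute $O(B\varepsilon^{-5/8})=o(\varepsilon^9)$ to the new deficit. The only other term is $2\phi h$. Since $|\phi|\le CB\tilde{\mathcal E}$, (3.1) bounds it by $C\varepsilon^9/L$. Finally $|\nabla^2\phi|\le C\varepsilon/B$. ∎

### 3.3 The planar rule

**Proposition 3.3.** *In dimension two there are a rule and exponents $T_0/2<S_0<T_0$ and $Z_0$ such that, with $\zeta=s^{-Z_0}$ in $G'$, we have (R1), (R3), $\nabla_x^2\phi=O_{G'}(s\tau)$ and $\phi=O_{G'}(1)$.*

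*Proof.* **1. One stage.** Let $\mathcal K$ be the class of states with
$$|D-\mathrm{Id}|,\ |h|\le r,\qquad|\nabla^k(D,h)|\le\varepsilon^k\quad(1\le k\le N_2).$$
The constants are chosen in the order $r,L,N_1,N_2,\varepsilon$. Mollify at scale $\varepsilon^{-1/2}$ with a compactly supported kernel having $N_2$ vanishing moments. The mollified state is slow to all orders. The remainder is $O(\varepsilon^{N_2/2})$ in $C^{N_2}$, and it is negligible for large $N_2$.

Apply Lemma 2.2 to $D-dx_1^2-\varepsilon^{N_1}dx_2^2$, with $s=\varepsilon$, $A=1$ and the coframe $(dx_2,r^{1/2}dx_1)$. Up to a negligible error this leaves
$$D=(1+O(r))\,dx_1^2+\varepsilon^{N_1}dx_2^2,\qquad|h|\le C.$$
Now use $r\varepsilon^{N_1}$ as the unit of amplitude and of $x_1$, and $r\varepsilon^{N_1/2}$ as the unit of $x_2$. Then $D-\mathrm{Id}$ and $h_{22}$ are $O(r)$. The other entries of $h$, and all derivatives, are $O(\varepsilon^{N_1/2})$.

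Repeat this with the axes exchanged and with $Cr$ in place of $r$. The two rescalings together are isotropic. The unit of deficit times the unit of Hessian is at most $r^{-2}$. Up to errors $O(\varepsilon^{N_1/2})$, the state now has the form in Lemma 3.2, with coefficients $a,c$ whose derivatives are $O(\varepsilon^{N_1/2})$.

Insert these coefficients into the correction of that lemma. For large $N_1$, the additional errors are negligible. In the original units we obtain $|D|\le D_*$ and $|h|\le h_*$, where $D_*h_*\le C/(r^2L)$. Each derivative costs at most a constant times $\varepsilon^4h_*D_*^{-1/2}$.

Set aside $\sigma_0\mathrm{Id}$ at the start, where $\sigma_0=2D_*/r$, and put $\tau_0=r\sigma_0/(2h_*)$. With amplitude unit $\tau_0$ and length unit $\ell_0=\tau_0/\sqrt{\sigma_0}$, the new state lies in $\mathcal K$. Moreover
$$\sigma_0^2/\tau_0\le C/(r^4L)<1$$
for large $L$. Fix all these constants.

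**2. Iteration.** A stage maps the normalized state $U$ to $\mathcal L\,U(\ell_0\,\cdot)+\mathcal F$. Here $\mathcal L$ and $\mathcal F$ are smooth functions, with bounded derivatives, of $x$ and of a finite jet of the mollified state. For large $N_2$ we have $|\mathcal L|\ell_0^{N_2}\le1/2$.

Rescale $z$ by a large fixed factor $K$ at each stage. Suppose $j\ge1$, or $j=0$ and $k>N_2$. Then the new bound for $\partial_z^j\partial_x^kU$ is at most half the old one, plus terms that are lower in the lexicographic order of $(j,k)$. By induction, every derivative stays bounded uniformly in the number of stages.

Given $S_0$, set aside $s^{S_0}\mathrm{Id}$ and perform $i$ stages, where $\sigma_0^i$ is comparable to $s^{S_0+1}$. This gives the assertions, with $T_0=(S_0+1)\log\tau_0/\log\sigma_0$ and $s^{-Z_0}\ge K^i$. For large $S_0$ we have $S_0<T_0<2S_0$. ∎

## 4 Adding two dimensions

Let $n=m+2$ and $x=(x_1,x_2,x')$. Fix a rule of type $(T,S)$ in dimension $m$ with $2S>T$. By iterating it, we may assume $T-S\ge2$ and $2S-T\ge1$. In this section $C$ and $c$ denote positive exponents depending only on $m$ and on this rule.

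### 4.1 Prepared states

**Definition 4.1.** A state is *prepared*, with data $(A,\delta_1,\delta_2,\delta,\zeta)$, if there are forms
$$\theta^1=dx_1+\xi\,dx_2+\xi^1\cdot dx',\qquad\theta^2=dx_2+\xi^2\cdot dx'$$
such that, in the gauge $G=(\sqrt{\delta_1}\,\theta^1/A,\ \sqrt{\delta_2}\,\theta^2/A,\ \sqrt\delta\,dx'/A;\ \zeta)$,
$$D=\delta_1(\theta^1)^2+\delta_2(\theta^2)^2+\delta|dx'|^2+O_G(sA^2),\qquad h=O_G(sA),\qquad\sqrt{\delta_i}\,\nabla\theta^i=O_G(sA).$$
A superscript on $\theta$ is an index in this definition and wherever these two forms are named. For the unindexed form $\theta$ introduced below, $\theta^2$ means $\theta\otimes\theta$.

**Proposition 4.2.** *Let $N$ be large. A prepared state with $\delta_1=\delta_2\ge\delta$ and $\xi=0$ can be corrected into a prepared state with $\xi=0$ and data*
$$\big(s^{2N}A,\ \ s^{N-C}\delta_1,\ \ s^{N-C}\delta_2,\ \ s^{N+N'}\delta,\ \ s^{-N''}\zeta\big),$$
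*where $N'=N^{2/3}+O(N^{1/2})$ and $N''\le(1-c)N$. In terms of the new data, $\phi=O_G(s^{-C_N}A)$ and $w=O_G(s^{-C_N}A^2)$. The bound $|\xi^1|+|\xi^2|=O(s^{-C_N})$ is preserved.*

The proof occupies the rest of this section. It consists of two *phases*. Each phase treats one index $u\in\{1,2\}$, and $b$ denotes the other index. We first perform a *gaining* phase with $u=2$, and then a *plain* phase with $u=1$.

At the start of a phase we rescale the amplitude and each of $x_1,x_2,x',z$ so that all five data equal $1$. In both cases $\theta^b(\partial_u)=0$. The form $\vartheta=\theta^u$ stays fixed during the phase.

### 4.2 Inner steps

Put $\epsilon=s^{C_0}$, with $C_0$ large compared with the exponents in the proof of Lemma 4.3. Those exponents do not depend on $\epsilon$.

Consider a tensor $\theta^2+g$, where $\theta$ is a 1-form with $\theta(\partial_b)=1+O(s)$ and $g$ involves only $dx'$. Let $(E,F,X_a)$ be the frame dual to $(\vartheta,\theta,dx')$. Given constants $A,\delta,\nu,\zeta$ and $\eta\ge0$, set
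$$\mu=\frac{\sqrt\delta}A,\qquad\beta=\epsilon\min\Big(\frac1A,\frac{\nu^2}\eta\Big),\qquad\Gamma=\delta\nu,\qquad G=(\nu\vartheta,\beta\theta,\mu\,dx';\zeta).$$
We call the tensor a *configuration* if
$$g=\delta|dx'|^2+O_G(sA^2),\qquad\nabla\theta=O_G(sA)+O_G(\eta)\,\vartheta\otimes\vartheta.\tag{4.1}$$
The constant $\eta$ is zero until Section 4.5.

We will always have $\nu,\zeta\ge1/\epsilon$ and $\mu,\beta\ge\nu/\epsilon$. Together with the initial bound on $\nabla\vartheta$ and the definition of $\beta$, this gives
$$\nu\nabla\vartheta=O_G(\epsilon),\qquad\beta\nabla\theta=O_G(\epsilon).\tag{4.2}$$

If $P(E,\cdot)=0$ and $P=O_G(sA^2)$, then $\theta^2+g+P$ is a configuration with the same parameters and the same $E$. Indeed, completing the square changes $\theta$ only by $O_G(sA^2\beta)$.

**Lemma 4.3 (inner step).** *Let $A'=\tau A$, $\delta'=\sigma\delta$, $\zeta'=\tau^{-1/2}\zeta$ and $\tau^{-1/2}\le\nu'/\nu\le\tau^{-1}$. By adding a symmetric gradient, a configuration can be changed into $\theta'^2+g'+\vartheta\odot Q$. Here $\theta'^2+g'$ is a configuration with the primed parameters and the same $E$ and $\eta$. With the frequencies of $G'$,*
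$$Q(E)=O\big(s^{-C}(A^2\nu^2+A\eta)\big),\qquad Q(F)=O(s^{-C}A\nu),\qquad Q(X_a)=O(s^{-C}A^2\nu\mu).\tag{4.3}$$
*Moreover $\theta'(X_a)=O(s^{-C}\sqrt\delta)$.*

*Proof.* For each point $y$, restrict the matrices
$$\delta^{-1}g(X_a,X_{a'})\qquad\text{and}\qquad(A\mu^2)^{-1}\operatorname{Sym}\nabla\theta(X_a,X_{a'})$$
to the affine $m$-plane through $y$ spanned by the vectors $X_a(y)$. Parametrize this plane by $\mu x'$. By (4.1), the restricted matrices are admissible near $y$. Apply the $m$-dimensional rule, evaluate at $y$, and undo the scaling. This defines a function $\psi$ and a 1-form $w_0$ involving only $dx'$.

To estimate them, use affine coordinates in which $G$ is Euclidean at a given point. Include the offset and the slope of the plane among the parameters $z$. By (4.2), the slope is $O(\epsilon)$ on a ball of fixed radius. So by (R3), $(\psi,w_0)$ differs by a relative error $\epsilon s^{-C}$ from the output of the rule on the parallel coordinate planes. On those planes (R1)–(R3) apply directly.

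Every frequency of $G'$ exceeds that of $G$ by at least $\tau^{-1/2}$. Hence
$$\psi=O_{G'}(s^{-C}A),\qquad\nabla^2\psi=O_{G'}(sA').$$
The tensor $R=g-d\psi^2+2\psi\operatorname{Sym}\nabla\theta+2\operatorname{Sym}\nabla w_0$ satisfies
$$\big(R(X_a,X_{a'})\big)=\delta'(\mathrm{Id}+O(s)),\qquad R=O_{G'}(s^{-C}A^2)+O(s^{-C}A\eta)\,\vartheta^2.$$

By (2.1), adding $2\operatorname{Sym}\nabla(w_0+\psi\theta)$ turns the configuration into $(\theta+d\psi)^2+R$. Its row along $E$ satisfies (4.3), since $E\psi=O(s^{-C}A\nu)$. Write the remainder as $\theta'^2+g'$ by completing the square. Then
$$\theta'=\theta+d\psi-(E\psi)\vartheta+O_{G'}(s^{-C}A^2\beta).$$
Since $A\beta\le\epsilon$, the last term does not affect (4.1). Neither does the change of $X_a$ by $O(s^{-C}\sqrt\delta)F$. By (4.2),
$$\nabla\big((E\psi)\vartheta\big)=\nabla^2\psi(\cdot,E)\otimes\vartheta+O_{G'}(\epsilon s^{-C}A).$$
Finally, a 2-tensor that is $O_G(sA)$ is also $O_{G'}(sA')$. This proves (4.1) for the new configuration. ∎

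**The first configuration.** At the start of a phase, set aside $r\vartheta^2$, where $r=O(s)$ is the sum of the multiples of $\vartheta^2$ used below. Apply Lemma 2.2 to
$$D-(\theta^b)^2-|dx'|^2-r\vartheta^2,$$
with $A=s^2$ and the gauge $(s^{-2}\vartheta,\ s^{-3/2}\theta^b,\ s^{-3/2}dx';1)$. The result annihilates $\partial_u$ and has size $O(s)$. The new Hessian has size $O(s^{-2})$, and the frequencies of both are at most $s^{-2}$.

Completing the square gives a configuration with $E=\partial_u$ and
$$\delta_0=1,\qquad\nu_0=\zeta_0=\epsilon^{-2},\qquad\eta=0,\qquad A_0\le\epsilon^4\ \text{arbitrary}.$$
For the $(E,E)$ entry of $\nabla\theta$ we use that $\theta(\partial_u)=0$ identically.

The error $O(s^k)$ in Lemma 2.2 is always taken with $k=N^2$ and left untouched until the end of the phase.

### 4.3 Outer steps

We construct configurations indexed by $q=0,\dots,M$. The row $\vartheta\odot Q_q$ produced together with configuration $q\ge1$ is removed by a true corrugation. Dropping the index $q$, put
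$$\lambda=(A^2\nu)^{-1/3},\qquad\hat A=\epsilon^{-1}\lambda^{-2},\qquad\hat G=\big(\lambda\vartheta,\ \epsilon(sA)^{-1}\theta,\ s^{-1}\mu\,dx';\ \zeta\big).$$
Our choices of parameters will satisfy the following two conditions, with $C_1$ a large constant.

**(a)** $\lambda\le\epsilon\min(\mu,\beta)$, and
$$\lambda/\nu=(A\nu^2)^{-2/3}\ge s^{-C_1\sqrt N}\max\big(1,\eta/(A\nu^2)\big).$$

**(b)** From each index to the next, $\lambda$ grows by a factor of at least $1/s$. The ratios $\mu/\lambda=(\Gamma\mu)^{1/3}$ and $1/(A\lambda)=(\nu/A)^{1/3}$ do not decrease.

Condition (b) holds for every inner step. Indeed, $\lambda$ grows by a factor between $\tau^{-1/3}$ and $\tau^{-1/2}$, while $\mu$ and $1/A$ grow by at least $\tau^{-1/2}$.

After index $q$, the $X_a$-components of $\theta$ change by a total of $O(s^{-C}\sqrt{\delta_q})$. Therefore $\hat G_q$ is equivalent to the gauge obtained by inserting any later $\theta$.

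We apply Lemma 2.2 in $\hat G$, with amplitude $\hat A$, to
$$\hat A^2\lambda^2\vartheta^2+\vartheta\odot Q.$$
By (a), the coframe and $Q$ are slow. Since $\hat A^2\lambda=\epsilon^{-2}A^2\nu$, the bounds (4.3) and (a) make $\vartheta\odot Q$ small in this normalization. The product $\hat A\lambda^2=\epsilon^{-1}$ is the same for all $q$. Hence, by (a) and (b), the current Hessian $h$ is slow and $O_{\hat G}(\hat A)$.

The lemma leaves a *residue* $P_q=O_{\hat G_q}(\hat A_q^2)$ with $P_q(E,\cdot)=0$. In particular,
$$P_q(X_a,X_{a'})=O(s^{-C}\Gamma_q/\lambda_q),\qquad P_q(F,F)=O(s^{-2}\nu_q/\lambda_q).\tag{4.4}$$
The mixed entries are bounded by the geometric mean of these two quantities.

The residue is held back until the first index $q'$ with $\nu_{q'}\ge\lambda_q$, and is then added to configuration $q'$. If that configuration comes from an inner step, then $\delta_{q'}\ge\tau\Gamma_{q'}/\lambda_q$. So $P_q=O_{G_{q'}}(sA_{q'}^2)$, and the addition is permitted, provided that
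$$\Gamma_{q'}\ge s^{-C}\Gamma_q,\qquad\nu_q/\lambda_q\le s^3(A_{q'}\beta_{q'})^2,\qquad\beta_{q'}\ge\epsilon/(sA_q).\tag{4.5}$$

### 4.4 The plain phase

Put $\rho=s^{1/\sqrt N}$, and use inner steps with $\nu_{q+1}=\nu_q/(\sigma\rho)$. Thus $\Gamma$ grows by $1/\rho$ at each step, and $A\nu^2$ increases. Choose $M$, and then $A_0$, so that
$$\lambda_M/\nu_M=s^{-C_1\sqrt N},\qquad s^N\le\hat A_M\le s^{N-C}.\tag{4.6}$$
This is possible because the first equation makes $\hat A_M$ a fixed multiple of $\nu_M^{-2}$. We obtain
$$M=\frac N{2S}+o(N),\qquad A_0=s^{(1-T/2S)N+o(N)},\qquad\delta_M=\Gamma_M\,s^{N/2+O(\sqrt N)}.\tag{4.7}$$
Here $\Gamma_M=s^{O(\sqrt N)}$.

Condition (a) holds because $2S>T$ makes $A_0$ very small, and because $A\nu^2$ is largest at $q=M$. By (a), each residue waits at least $C_1\sqrt N/T$ steps. During that time $\Gamma$ grows by $s^{-C_1/T}$. Since $A\beta=\epsilon$, (4.5) holds when $C_1$ is large.

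Some residues have not been added by index $M$. Continuing the sequence of parameters beyond $M$ shows that their $X$-entries are $O(s\delta_M)$. Their $(F,F)$ entries are $O(s)$.

**The end of a phase.** Let the last part of $r\vartheta^2$ be $\delta_u\vartheta^2$, where $\delta_u=s^{N-1}/\epsilon$. We claim that the state is prepared, with the forms $\vartheta$ and $\theta/\theta(\partial_b)$ and the data
$$A=s^N,\qquad\delta_u=s^{N-1}/\epsilon,\qquad\delta_b=1,\qquad\delta=\delta_M,\qquad\zeta=\zeta_M/\epsilon.\tag{4.8}$$

The frequencies of this gauge dominate those of $G_M$ and $\hat G_M$. The bounds on the residues give the condition on $D$. The condition on $h$ follows from $\hat A_q\lambda_q^2=\epsilon^{-1}=s\delta_u/A$, from (b), and from $A\le\hat A_M\le s^{c\sqrt N}A_M$. The condition on $\nabla\theta$ follows from (4.1), since
$$A_M\nu_M^2+\eta\le1,\qquad A\le A_M,\qquad A_M^2\nu_M^2\le\delta_u.$$
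The condition on $\nabla\vartheta$ follows as in (4.2). Also $\zeta=s^{-NT/(4S)+o(N)}$, and $T/(4S)<1/2$.

In the plain phase $E=\partial_1$ throughout, so $\theta(\partial_1)=0$, as Definition 4.1 requires.

### 4.5 The gaining phase

Now $u=2$, and Definition 4.1 allows $\theta(\partial_2)\ne0$. We use this freedom once, in a *reset*, to reach a configuration with
$$\Gamma=\gamma:=s^{N^{2/3}}.$$

**1. Before the reset.** Take $A_0=s^{N^{5/6}}$, and use inner steps with $\nu_{q+1}=\tau^{-1/2}\nu_q$. No residue is added to a configuration during these steps. The product $A\nu^2$ is constant, so $\nu_q/\lambda_q\le s^{cN^{5/6}}$ and (a) holds. The quantity $\Gamma_q$ decreases by the factor $\sigma\tau^{-1/2}\le s^{1/2}$ at each step.

Let $q_0=O(N^{2/3})$ be the first index with $\Gamma_{q_0}\le\gamma^2$, and put
$$\nu_*=\lambda_{q_0},\qquad\delta_*=\gamma/\nu_*,\qquad B=\sum_{q\le q_0}P_q.$$
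By (4.4), the $X$-entries of $B$ are $O(K\delta_*)$, where $K=\gamma^{-C}$. Their frequency along $E$ is at most $\nu_*$. This is the part of the error that the reset must absorb.

Let $J=m(m+1)/2$. Choose constant covectors $\omega_1,\dots,\omega_J$ in $x'$ whose squares form a basis of the symmetric tensors and sum to $|dx'|^2$. Put $\omega_{J+j}=\omega_j$. We will use $2J$ waves, with relative slopes $b_j$ and frequencies $\mu_j$ related by
$$\mu_{j+1}=\mu_jb_jb_{j+1}/s,\qquad b_{2J+1}=1,\qquad\mu_*=\mu_{2J+1}.$$
The ratio $\mu_*/\mu_j$ depends only on $b_j,\dots,b_{2J}$. So we may define, by descending recursion,
$$b_{2J}=K/s,\qquad b_{j-1}=Kb_j\,\mu_*/\mu_j\qquad(J+2\le j\le2J).\tag{4.9}$$

Continue the inner steps up to the last index $q_1$ with $\delta_{q_1}\ge s^{-2}b_{J+1}^2\delta_*$. Then $q_1$ is of order $N^{5/6}$. Until the end of Step 2, unindexed quantities refer to configuration $q_1$. Set
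$$b_1=\dots=b_J=\sqrt{\delta/\delta_*},\qquad\mu_1=W\mu,\qquad A_*=\sqrt{\delta_*}/\mu_*.$$
The number $W$ is fixed in Step 3, and it satisfies $W\ge s^{-cN}$. All $b_j$, and the ratio $\mu_*/\mu_1$, are at most $\gamma^{-C}$. On the other hand,
$$\nu/\nu_*\le\Gamma_{q_1}/\gamma\le s^{cN^{5/6}}.$$
Thus $1/W$ and $\nu/\nu_*$ are smaller than any fixed power of $\gamma$.

**2. The reset.** Let $B_0$ be the tensor in $dx'$ having the same $X$-entries as $B$. Write
$$g+B_0-\delta_*|dx'|^2=\sum_{j=1}^{2J}a_j^2\,\omega_j^2 .$$
For $j>J$ we take $a_j^2$ to be $b_j^2\delta_*$ plus the corresponding coefficient of $B_0$. The first $J$ coefficients are then determined by $g$. We have $a_j=b_j\sqrt{\delta_*}(1+O(s))$, and
$$Ea_j=O(\sqrt\delta\,\nu)\quad(j\le J),\qquad Ea_j=O(K\sqrt{\delta_*}\,\nu_*/b_j)\quad(j>J).\tag{4.10}$$

With $\varphi_j=\mu_j\,\omega_j\cdot x'$, put
$$\psi_j=\frac{\sqrt2\,a_j}{\mu_j}\sin\varphi_j,\qquad w_j=\frac{a_j^2\sin2\varphi_j}{4\mu_j}\,\omega_j-\frac{\cos2\varphi_j}{8\mu_j^2}\,d(a_j^2).$$
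A direct computation gives
$$R_j:=a_j^2\omega_j^2-d\psi_j^2+2\operatorname{Sym}\nabla w_j=-\mu_j^{-2}\Big(2\sin^2\varphi_j\,(da_j)^2+\tfrac14\cos2\varphi_j\,\nabla^2(a_j^2)\Big).$$
Let $\Psi=\sum\psi_j$. Using (2.1) repeatedly, we can add a symmetric gradient that turns $\theta^2+g+B$ into $(\theta+d\Psi)^2+\delta_*|dx'|^2+R$, where
$$R=B-B_0+\sum_jR_j+2\sum_j\psi_j\Big(\operatorname{Sym}\nabla\theta+\sum_{i<j}\nabla^2\psi_i\Big).$$

For a large exponent $C_2$, put
$$\eta=\gamma^{-C_2}A_*\nu_*^2,\qquad\beta_*=\epsilon\gamma^{C_2}/A_*,\qquad\zeta_*=\gamma^{-2C_2}\zeta,\qquad G_*=(\nu_*\vartheta,\beta_*\theta,\mu_*dx';\zeta_*).$$
We estimate each term in this gauge.

- **The old $\nabla\theta$.** Its $(\cdot,E)$ entries vanish, because $\theta(\partial_u)=0$. Each other $x$-entry gains a factor $1/W$ or $\nu/\nu_*$, up to powers of $\gamma$. The $z$-entries are controlled by the choice of $\zeta_*$.
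- **The tensors $B-B_0$ and $R_j$.** The first is negligible by (4.4). The $(E,E)$ entry of $R_j$ is $O(A_*\eta)$, and its other entries gain a factor $1/W$.
- **The Hessians $\nabla^2\psi_i$.** The $(X,X)$ entries are $O(a_i\mu_i)=O(sA_*\mu_*^2)$. The $(E,X)$ entries obey the bounds (4.10), so they are $O(sA_*\nu_*\mu_*)$. The $(E,E)$ entry is $O(\gamma^{-C}A_*\nu_*^2)$. Entries involving $F$ gain a factor $1/W$, and those involving $z$ are controlled by $\zeta_*$.
- **The products $\psi_j\nabla^2\psi_i$ for $i<j$.** The $(X,X)$ entries are $O(\delta_*b_ib_j\mu_i/\mu_j)=O(s\delta_*)$. The $(E,X)$ entries are negligible for $i\le J$. For $i>J$, (4.9) and (4.10) bound them by
$$\frac{K\delta_*\nu_*b_j}{b_i\mu_j}\le\frac{\delta_*\nu_*}{\mu_*}=A_*^2\nu_*\mu_*.$$

Consequently $\theta+d\Psi$ satisfies (4.1) with the starred parameters. The row of $R$ satisfies (4.3) with these parameters, and the rest of $R$ is $O_{G_*}(sA_*^2)$.

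Now replace $E$ by
$$E_*=E-\frac{E\Psi}{1+F\Psi}\,F,$$
which annihilates $\theta+d\Psi$. We have $E\Psi=O(\gamma^{-C}A_*\nu_*)$ and $X_a\Psi=O(\sqrt\delta)$. Hence $G_*$ and all the earlier gauges $\hat G_q$ are unchanged, up to equivalence, when $\theta$ is replaced by $\theta+d\Psi$.

Split $R$ and the residues $P_q$, $q_0<q\le q_1$, along $E_*$. The row of $P_q$ comes from $(E\Psi)P_q(F,\cdot)$. By (4.4), its size also obeys (4.3), and its frequency along $E_*$ is at most $\lambda_{q_1}$. Let $\vartheta\odot Q_{q_1+1}$ be the sum of all these rows. The remaining part of each $P_q$ still satisfies (4.4).

Completing the square, we obtain configuration $q_1+1$, with the starred parameters and $\Gamma=\gamma$. Condition (b) holds across the reset because $W\ge s^{-cN}$. In particular $Q_{q_1+1}$ is slow in $\hat G_{q_1+1}$, and the outer step applies.

**3. After the reset.** Continue as in the plain phase, with $\nu_{q+1}=\nu_q/(\sigma\rho)$. Choose $M$, and then $W$, so that (4.6) holds. This gives
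$$M=\frac N{2S}+o(N),\qquad W=s^{-(1-T/2S)N+o(N)},$$
as required in Step 1.

The product $A\nu^2$ grows by at least $s^{-1/2}$ at each step. So it exceeds $\eta$ after $O(N^{2/3})$ steps, and from then on $A\beta=\epsilon$. During those first steps, $A\beta\ge\epsilon\gamma^{C_2}$ and $\lambda/\nu\ge s^{-cN}$. Thus (a) holds.

We check (4.5). A residue with $q>q_1$ is added at an index where $A\beta=\epsilon$, so the argument of Section 4.4 applies. A residue with $q_0<q\le q_1$ has $\lambda_q>\nu_*$, so it is added after a further inner step. For such a residue,
$$\Gamma_q\le\gamma^2,\qquad\Gamma_{q'}\ge\gamma,\qquad\nu_q/\lambda_q\le s^{cN^{5/6}},\qquad A_{q'}/A_q\le1/W,$$
and (4.5) follows.

The phase ends with the data (4.8), exactly as before. This time
$$\delta_M=\gamma\,s^{N/2+O(\sqrt N)}.$$

*Proof of Proposition 4.2.* Perform the gaining phase and then the plain phase, and multiply the two sets of factors in (4.8).

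It remains to remove $\xi$. The vector $E$ changed only at the reset, and $E_*=\partial_2-\xi\partial_1$. Hence $\xi=O_{G_*}(s)$. After the second phase we have $\delta_1=\delta_2$ again. So replacing the form $\theta^1$ by $\theta^1-\xi\theta^2$ preserves Definition 4.1.

Each phase changes $\xi^b$ by $O(s^{-C}\sqrt{\delta/\delta_b})$, where the data are taken at the start of the phase. This is $O(s^{-C_N})$. The bounds on $\phi$ and $w$ hold because there are finitely many steps, each with bounds that are powers of $s$ and with frequencies below the final ones. ∎

## 5 Proof of the main lemma

### 5.1 The planar rule in a moving frame

Proposition 4.2 loses a fixed power of $s$ in the first two directions and gains a large power in the others. The next proposition does the opposite. Its constant $C$ depends only on $n$.

**Proposition 5.1.** *Consider a prepared state with $\xi=0$ and all data equal to $1$. For $J\in\mathbb N$, let $G$ be the gauge with the same forms and the data*
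$$A=s^{T_0J+C},\qquad\delta_1=\delta_2=s^{S_0J},\qquad\delta=\zeta=s^{-CJ}.$$
*There is a correction with new deficit $O_G(A^2)$, with $\nabla_{x,z}^2\phi=O_G(A)$, and with $\phi,w=O_G(s^{-CJ})$.*

*Proof.* We work on the planes $x'=\text{const}$, and we write $\sigma=s^{S_0}$ and $\tau=s^{T_0}$. The field $\Xi=(\xi^1,\xi^2)\in\mathbb R^{2m}$ may be large, but its derivatives are bounded in the initial gauge.

Choose cutoffs $\chi_0,\dots,\chi_{J-1}$ supported in $(-1,1)^{2m}$ and equal to $1$ on $[-\frac12,\frac12]^{2m}$. Require that each $\sqrt{1-\chi_q^2}$ be smooth, and that $\chi_q=1$ near the support of $\chi_{q+1}$.

Let $\Lambda=s^{-C_3J}$. At step $q$, the patch with index $\mathbf a=(\mathbf a^1,\mathbf a^2)\in\mathbb Z^{2m}$ has the cutoff $\chi_q(\Xi/\Lambda-\mathbf a)$. On that patch we use the planar coordinates $x_i+\Lambda\mathbf a^i\cdot x'$, with $(x',z)$ as parameters. The data have frequency at most $\Lambda$ in these parameters. Along the planes, derivatives of the cutoffs are $O(1/\Lambda)$. For large $C_3$ the terms containing them are negligible, so we treat the cutoffs as constant on the planes.

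Colour the patches by the parity of $\mathbf a$, using the colours $k=0,\dots,4^m-1$. Patches of the same colour are disjoint. Let $\chi_{q,k}$ be the sum of the cutoffs of colour $k$, and put
$$\omega_{q,k}=\prod_{j<k}(1-\chi_{q,j}^2)^{1/2}.$$
The squares of the weights $\omega_{q,k}\chi_{q,k}$ sum to $1$. In step $q$ we treat the colours in increasing order, and colour $k$ uses the amplitude unit $\tau^{q+2k}$.

We claim that, just before colour $k$ is treated in step $q$, the deficit on the planes is
$$(1-\omega_{q,k}^2)\,\sigma^{q+1}\mathrm{Id}+\omega_{q,k}^2\,g+O(s\sigma^{q+1}),\qquad g=\sigma^q(\mathrm{Id}+O(s)).$$

Near the support of $\chi_{q,k}$, we have $\chi_{q',k}=1$ for all $q'<q$. So no higher colour has acted there. Earlier actions of colour $k$ and of lower colours leave $(g,h)$ admissible at the amplitude $\tau^{q+2k}$.

Let $(\phi,w)$ be the correction of Proposition 3.3 for $(g,h)$, and let $g^+$ be its new deficit. Dropping the indices, apply the correction $(\omega\chi\phi,\ \omega^2\chi^2w)$. It turns $\omega^2g$ into
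$$\omega^2\chi^2g^++\omega^2(1-\chi^2)\Big(g+\frac{2\chi}{1+\chi}\,\phi h\Big)+2\omega\chi(1-\omega)\,\phi h.$$
We have $\phi h=O(s\sigma^q)$, so the bracket serves as the next $g$.

The last term is nonzero only where a lower colour has nonzero cutoff. Only colours below $k$ have acted at such points. There $h$ is smaller by a factor $\sigma$ in the present units, so the last term is $O(s\sigma^{q+1})$. This proves the claim.

After $J$ steps, the entries along the planes obey the asserted bounds, with $A=\tau^{J+2\cdot4^m}$. Each of the $4^mJ$ applications of the rule multiplies the remaining frequencies by at most $s^{-C}$. So all other entries and frequencies are at most $s^{-CJ}$. Enlarging $C$ in the definition of $\delta$ and $\zeta$ covers them. ∎

### 5.2 Conclusion of the induction

*Proof of Main Lemma 1.1.* By Corollary 2.3 and the restriction property in Section 2.2, it suffices to pass from dimension $m$ to dimension $m+2$.

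Set aside $\sigma\,\mathrm{Id}$, where $\sigma\le s$ is chosen below. An admissible state is then prepared, with $\theta^i=dx_i$ and data $(A_0,1,1,1,1)$, for any $A_0\le1$.

Apply Proposition 4.2 a number $I$ of times. Then apply Proposition 5.1, after rescaling, with $J=C_4I$. Choose the integer $C_4$ so that $(2S_0-T_0)C_4\ge2C+1$. It does not depend on $N$. The final data satisfy
$$A=A_0\,s^{2NI+T_0J+C},\qquad\delta_1=\delta_2=s^{(N-C)I+S_0J},$$
$$\delta=s^{(N+N')I-CJ},\qquad\zeta=s^{-N''I-CJ}.$$
In particular,
$$\delta_1^2/A\le A_0^{-1}s^{I-C}.\tag{5.1}$$

Now fix $N$ so large that $N'\ge(C+S_0)C_4$ and $cN\ge CC_4$. Then $\delta\le\delta_1$ and $A\zeta^2\le A_0$. These two inequalities also hold after each application of Proposition 4.2.

The coefficients $\xi^i$ are $O(s^{-C_N})$, with $C_N$ independent of $I$. So in Euclidean terms, after enlarging $C_N$:

- the final deficit is $O(s^{-C_N}\delta_1)$;
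- all $x$-frequencies are at most $s^{-C_N}\sqrt{\delta_1}/A$;
- $\nabla_x^2\phi=O(s^{-C_N}\delta_1/A)$ and $\nabla_z^2\phi=O(s^{-C_N}A_0)$, and the mixed derivatives are bounded by the geometric mean.

For the last item we use that $\delta_1/A$ increases, while $A\zeta^2\le A_0$, along the construction.

Choose
$$A_0=s^{2C_N+1},\qquad\sigma=s^{-2C_N-1}\delta_1,\qquad\tau=A.$$
Then $\zeta\le\tau^{-1/2}$, and (R1)–(R3) follow. The choice of $A_0$ also keeps the total radius of dependence bounded. By (5.1), $\sigma^2/\tau\le s^{I-C-6C_N-3}$. For large $I$ this gives $2S>T$. ∎

## 6 Proof of one stage induction and Theorem 1.2

Take a rule from Main Lemma 1.1. By iterating it, and then increasing $T$ if necessary, we may assume
$$\alpha_n:=\frac{S-2}{2T-S}\in\Big(\frac13,\frac12\Big].$$
We treat (NK) first. Extend the data to a neighbourhood of $\overline\Omega$, and write $u^*e=\nabla u^T\nabla u$.

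**Proposition 6.1 (Stage).** *Fix $s$ small. Let $\delta$ be small and $\lambda\delta$ large, depending on $s$ and $g$. Suppose that*
$$|g-u^*e-\delta\,\mathrm{Id}|\le s\delta,\qquad|\nabla^2u|\le\delta^{1/2}\lambda.\tag{6.1}$$
*Then, on a domain smaller by $C/\lambda$, there is $u'$ satisfying (6.1) with $\delta'=s^{S-2}\delta$ and $\lambda'=s^{S/2-T}\lambda$, and*
$$\lambda\|u'-u\|_0+\|\nabla(u'-u)\|_0\le C(s,g)\,\delta^{1/2}.$$

*Proof.* Mollify $u$ and $g$ at the scale $\ell=s/\lambda$. Let $\mathbf n$ be the unit normal of $u_\ell$, and put
$$D=g_\ell-u_\ell^*e-\delta'\mathrm{Id},\qquad h=\nabla^2u_\ell\cdot\mathbf n.$$
The standard commutator estimate [CDS] gives
$$|\nabla^k(u_\ell^*e-(u^*e)_\ell)|\le C_k\,\ell^{2-k}\|\nabla^2u\|_0^2\le C_ks^2\delta\,\ell^{-k}.$$
Hence $(D,h)$ is admissible in the length unit $\ell$ and the amplitude unit $\delta^{1/2}\ell$. Let $(\phi,w)$ be the correction given by the rule, and set
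$$u'=u_\ell+\phi\,\mathbf n-\nabla u_\ell\,(u_\ell^*e)^{-1}w.$$
By (R3), expanding the induced metric gives
$$u'^*e=u_\ell^*e+d\phi^2-2\phi h-2\operatorname{Sym}\nabla w+O\big(C(s,g)\,\delta^{3/2}\big).$$
So (R1) yields
$$|g-u'^*e-\delta'\mathrm{Id}|\le Cs^S\delta+C(s,g)\,\delta^{3/2}+\ell\|g\|_1\le s\delta'.$$
By (R2) and (R3),
$$|\nabla^2u'|\le Cs^{S-T}\delta^{1/2}\lambda+C(s,g)\,\delta\lambda\le s^{S-T-1}\delta^{1/2}\lambda=\delta'^{1/2}\lambda'.$$
The remaining estimate follows from (R3). ∎

*Proof of Theorem 1.2.* **Part 1.** After a slight contraction, the given immersion is strictly short on a neighbourhood of $\overline\Omega$. For small $\delta_0$, apply the $C^1$ Nash–Kuiper theorem [N], [Ku] to the metric $g-\delta_0\mathrm{Id}$, and smooth the result. We obtain $u_0$, uniformly close to the given map, which satisfies (6.1) with $\delta_0$ and every sufficiently large $\lambda_0$.

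Since $\alpha_n\le1/2$, the product $\lambda_q\delta_q$ does not decrease, so Proposition 6.1 can be iterated. The total loss of domain is $O(1/\lambda_0)$. Interpolation gives
$$\|u_{q+1}-u_q\|_{1,\alpha}\le C\delta_q^{1/2}\lambda_q^\alpha,$$
which is summable for $\alpha<\alpha_n$. The limit $u$ solves (NK), and
$$\|u-u_0\|_0\le C/\lambda_0,\qquad\|\nabla(u-u_0)\|_0\le C\delta_0^{1/2}.$$

If the given map is an embedding, $u_0$ can be chosen to be one. For small $\delta_0$, the second bound makes $u$ injective on pairs of points closer than a distance depending only on $u_0$. For large $\lambda_0$, the first bound handles all other pairs.

**Part 2.** Repeat the argument with $2\mathcal A$ in place of $g$, with $dv^2+2\operatorname{Sym}\nabla w$ in place of $u^*e$, and with $h=\nabla^2v_\ell$. The initial approximation comes from the $C^1$ flexibility of (‡), proved in [L]. If the rule gives $(\phi,\tilde w)$, set
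$$v'=v_\ell+\phi,\qquad w'=w_\ell-\tilde w-\phi\,\nabla v_\ell.$$
Now (1.1) holds exactly, and $v_q$ obeys the same estimates as $u_q$. The gradients $\nabla v_q$ stay bounded, so (R3) gives $\|w_q\|_2\le C\delta_q^{1/2}\lambda_q$ and $\|w_{q+1}-w_q\|_1\le C\delta_q^{1/2}$. Hence $(v_q,w_q)$ converges in $C^{1,\alpha}$ to a solution of (‡). For large $\lambda_0$, this solution is uniformly close to $(v^\flat,w^\flat)$. ∎
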